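\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}
\title[Plane solitary waves in crystals]{Asymptotic stability of plane solitary
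waves in crystals for arbitrary directions of propagation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove orbital and asymptotic stability in the energy space for plane solitary
waves in Hamiltonian lattices of dimension $d\ge2$ with vector displacements.
The direction of propagation may be irrational, in which case the linearized
equation is not periodic in any moving frame. For waves of any amplitude we
show that a spectral hypothesis implies nonlinear stability. We then construct
small waves in every nondegenerate direction and verify the hypothesis for
them. This covers all directions in the triangular and face-centered cubic
Lennard-Jones crystals.

The wave is modulated by its arrival time at each atom. The arrival time solves
a viscous wave equation on the lattice, whose divergence structure comes from
the local conservation of energy.
\end{abstract}
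\maketitle

\section{Introduction}
\label{sec:intro}
This paper concerns plane solitary waves in a crystal of dimension $d\ge2$.
After a linear change of coordinates, the atoms are labelled by $n\in\Z^d$.
Their displacements $q(t,n)\in\R^m$ satisfy
\begin{equation}
\label{eq:lattice}
\ddot q+D^*F(Dq)=0,\qquad D^*F(Dq):=\sum_{b\in B}D_b^*F_b(D_bq).
\end{equation}
Here $B\subset\Z^d\setminus\{0\}$ is a finite set of bonds containing the unit
vectors $e_1,\dots,e_d$, and
$$D_bq(n)=q(n+b)-q(n),\qquad D_b^*f(n)=f(n-b)-f(n).$$
The force $F_b=V_b'$ is the gradient of a smooth potential, which may be zero.
We normalize $V_b(0)=0$ and $F_b(0)=0$, and put $K_b=V_b''(0)$ and
$K=\operatorname{diag}(K_b)$. The energy space is the set of states with
$u:=(Dq,\dot q)\in l^2$. We assume that the crystal is stable in the following
sense.
\begin{itemize}
\item[(H1)] $K_b\ge0$ for all $b$. There is a quadratic form $E(q)$ in finitely
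many differences $q(j)-q(0)$ such that $E(q)\gtrsim|Dq(0)|^2$ and
$\sum_nE(q(n+\cdot))=\sum_nKDq\cdot Dq$ for finitely supported $q$.
\end{itemize}
This is trivial if every $K_b$ is positive definite. It also allows unstressed
central forces, for which $K_b$ has rank one and $V_b$ is not convex.

A plane solitary wave with slowness vector $k\in\R^d$ is a solution
$q=Q_k(t-k\cdot n)$ with $Q_k(-\infty)=0$ whose velocity $Q_k'\not\equiv0$ is
localized. We write
$$r_k(s)=\bigl(Q_k(s-k\cdot b)-Q_k(s)\bigr)_{b\in B},\quad u_k=(r_k,Q_k'),\quad
\Gamma(k)=\sum_b(k\cdot b)^2K_b.$$
The number $\|\Gamma(k)\|^{1/2}$ is the ratio of the largest speed of sound in
the direction of $k$ to the speed of the wave.

For $d=m=1$, Friesecke and Pego \cite{FP} proved that small solitary waves are
asymptotically stable in exponentially weighted spaces. Mizumachi and Pego
\cite{MP} did the same for Toda solitons. Mizumachi \cite{M1} then obtained
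stability in the energy space. All these results rest on a property of the
linearized equation in a weighted space, and we first formulate its
counterpart for a crystal.

Fix $k_0$ and $a>0$, and put $Q=Q_{k_0}$, $A(s)=F'(r_{k_0}(s))$ and
$\la f,g\ra=\int_\R f\cdot g\,ds$. Let $L^2_a=e^{as}L^2(\R)$ and
$H^2_a=e^{as}H^2(\R)$. On functions $e^{i\theta\cdot n+\sigma t}Y(t-k_0\cdot n)$,
the linearized operator $\cL=\pd_t^2+D^*A(t-k_0\cdot n)D$ acts by
$$L(\theta,\sigma)=(\pd_s+\sigma)^2+D_\theta^*AD_\theta ,$$
where $D_{\theta,b}Y=e^{i\theta\cdot b}Y(\cdot-k_0\cdot b)-Y$ and
$D_{\theta,b}^*Y=e^{-i\theta\cdot b}Y(\cdot+k_0\cdot b)-Y$. We write
$L(\theta)=L(\theta,0)$, also for complex $\theta$, and
$\T^d=\R^d/2\pi\Z^d$.
\begin{itemize}
\item[(P1)] There is a smooth family of waves $Q_k$ for $k$ near $k_0$, with
$|\pd_k^\alpha\pd_s^jQ_k(s)|\le C_{\alpha j}e^{-4a|s|}$ for $j\ge1$.
\item[(P2)] $\sum_b4\sinh^2(ak_0\cdot b/2)K_b<a^2I$. In particular
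$\varsigma_0:=\|\Gamma(k_0)\|^{1/2}<1$.
\item[(P3)] $L(\theta,\sigma)$ is injective on $H^2_{a'}$ if $a'\in[a/2,a]$ and
$(\theta,\sigma)\in\T^d\times[0,\infty)\setminus\{(0,0)\}$. The kernel of
$L(0)$ in $H^2_a$ is spanned by $Q'$.
\end{itemize}
Fix a real $\zeta\in C_c^\infty(\R)$ with $\la\zeta,Q'\ra=1$. Translating the
profiles, we may assume that $\la Q_k,\zeta\ra$ is independent of $k$. We will
see that for complex $\theta$ near $0$, the equations
\begin{equation}
\label{eq:Delta}
L(\theta)Z(\theta)=\Delta(\theta)\zeta,\qquad\la Z(\theta),\zeta\ra=-1
\end{equation}
define analytic functions $Z(\theta)\in H^2_a$ and $\Delta(\theta)\in\C$.
Moreover
\begin{equation}
\label{eq:Dexp}
\Delta(\theta)=\Delta_2(\theta)+i\Delta_3(\theta)+O(|\theta|^4),
\end{equation}
where $\Delta_2(\theta)=G\theta\cdot\theta$ is a real quadratic form and
$\Delta_3$ is a real cubic form. Put $g=-Gk_0$. We call an analytic function of
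the form \eqref{eq:Dexp} \emph{dissipative} if $g\cdot k_0>0$, if $\Delta_2$ is
positive definite on $g^\perp$, and if $(g\cdot\theta)\Delta_3(\theta)>0$ at
every real zero $\theta\ne0$ of $\Delta_2$.
\begin{itemize}
\item[(P4)] $\Delta$ or $-\Delta$ is dissipative.
\end{itemize}
\begin{remark}
The equation $\Delta=0$ is the dispersion relation of long ripples on the
front. Condition (P4) says that these ripples have real speeds and are damped
diffusively.
\end{remark}

Our first result requires neither small amplitude nor a rational direction. We
write $\nabla=(D_{e_1},\dots,D_{e_d})$.
\begin{theorem}
\label{thm:1}
Assume {\rm(H1)} and {\rm(P1)--(P4)}, and let $\varsigma\in(\varsigma_0,1)$.
There exist $\delta_0>0$ and $C$ with the following property. Let $q$ be a
solution to \eqref{eq:lattice} with
$\delta:=\|u(0,n)-u_{k_0}(-k_0\cdot n)\|_{l^2}\le\delta_0$. Then $q$ exists for
all $t\ge0$, and there is a function $T:\Z^d\to\R$ such that, with
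$k(n)=\nabla T(n)$,
\begin{gather}
\label{eq:orb}
\sup_{t\ge0}\|u(t,n)-u_{k_0}(t-T(n))\|_{l^2}\le C\delta,\\
\label{eq:mod}
\|k-k_0\|_{l^\infty}+\|\nabla k\|_{l^2}\le C\delta,\qquad
\lim_{|n|\to\infty}k(n)=k_0,\\
\label{eq:asym}
\lim_{t\to\infty}\|u(t,n)-u_{k(n)}(t-T(n))\|_{l^2(k_0\cdot n\ge\varsigma t)}=0.
\end{gather}
If $d\ge3$, then \eqref{eq:asym} also holds with $u_{k_0}$ in place of
$u_{k(n)}$.
\end{theorem}
\begin{remark}
By \eqref{eq:mod}, the wave recovers its original speed and direction. In
particular, for $d=2$ the limit \eqref{eq:asym} holds with $u_{k_0}$ in the
$l^\infty$-norm. This differs from the chain, where the limiting speed depends
on the perturbation.
\end{remark}

Solitary waves in two-dimensional mass-spring lattices were constructed by
Friesecke and Matthies \cite{FM}, and in general directions by Chen and Herrmann
\cite{CH}. The KP-II approximation was justified on finite time intervals in
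\cite{HP,PS}. The closest result to ours is due to Yamazaki \cite{Y}, who
recently proved linear asymptotic stability of line solitary waves in
two-dimensional FPU lattices. For continuous models, nonlinear stability of line
solitary waves was proved by Mizumachi \cite{M2} for KP-II and by Mizumachi and
Shimabukuro \cite{MS} for the Benney--Luke equation. There the local speed and
phase are functions of time and of the transverse variable, and they obey a
system of Burgers type.

This description does not fit a lattice. If the direction is irrational, there
may be no transverse lattice to carry the modulation parameters, and Floquet
theory is unavailable. The same obstacle led Hoffman, Hupkes and Van Vleck
\cite{HHV} to restrict their stability theory for dissipative lattices to
rational directions.

We use instead the symmetry $(t,n)\mapsto(t+k_0\cdot j,n+j)$, $j\in\Z^d$, which
is present in every direction. Our only modulation parameter is the arrival time
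$T(n)$, as in Whitham's geometrical shock dynamics \cite{W}. It is determined by
an integral in time at each atom, so no small divisors appear. From \cite{M1} we
borrow the idea of subtracting the small solution generated by the perturbation
alone. That solution is controlled by a virial estimate in the manner of
\cite{K,MM}. The remainder is estimated in a weighted space, as in \cite{PW,FP}.
For $d=2$ the quadratic term in the equation for $T$ is not perturbative. We
control it by a cancellation, which holds because the energy flux of a plane
wave is the gradient of its action.

We now turn to waves for which we can check the hypotheses. Suppose that $k_*$
satisfies the following condition.
\begin{itemize}
\item[(H2)] The largest eigenvalue of $\Gamma(k_*)$ is $1$ and is simple. Its
unit eigenvector $\be$ satisfies
$\alpha:=\sum_b(k_*\cdot b)^3V_b'''(0)[\be,\be,\be]\ne0$.
\end{itemize}
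Up to the normalization of $|k_*|$, this is a condition on the direction. Put
$\mu=\frac1{12}\sum_b(k_*\cdot b)^4K_b\be\cdot\be>0$.
\begin{theorem}
\label{thm:2}
Assume {\rm(H1)} and {\rm(H2)}. For every sufficiently small $\eps>0$, there is
a plane solitary wave with $k_0=(1-\mu\eps^2)^{1/2}k_*$ and
$$Q'(s)=-\frac{3\mu}{\alpha}\eps^2\sech^2(\eps s/2)\,\be+o(\eps^2)$$
that satisfies {\rm(P1)--(P4)} with $a=\eps/8$. Hence it is stable in the sense
of Theorem \ref{thm:1}.

The hypotheses hold in every direction for the triangular and the face-centered
cubic lattices with nearest neighbor Lennard-Jones interaction at the
equilibrium spacing.
\end{theorem}
For the scalar FPU lattice with $V_{e_j}=V$ and $V''(0)>0$, condition (H2) reads
$V'''(0)\sum_jk_{*,j}^3\ne0$. We do not verify (P3) and (P4) for large waves,
and the threshold $\delta_0$ depends on the wave.

Section \ref{sec:2} contains the virial lemma, the linear theory and the
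estimate for the equation of the arrival time. Theorem \ref{thm:1} is proved in
Section \ref{sec:3}, and Theorem \ref{thm:2} in Section \ref{sec:4}.

We end with some notation. We write $|f|^\#(n)$ for the sum of $|f|$ over a ball
about $n$ of fixed radius, which may grow from line to line. We put
$\nabla^*f=\sum_jD_{e_j}^*f_j$. With $S_j=\{n:j\le k_0\cdot n<j+1\}$, let
$$\|f\|_S=\sup_j\|f\|_{l^2(S_j)},\qquad\|f\|_*=\sum_j\|f\|_{l^2(S_j)}\le\|f\|_{l^1}.$$
Let $X=l^2(\Z^d;H^2_a)$ and $Y=l^2(\Z^d;L^2_a)$. The spaces $\tilde l^2$,
$\tilde X$ and $\tilde Y$ carry the additional weight $e^{-\sigma_0k_0\cdot n}$,
where $\sigma_0\in(0,a/2]$ is fixed in Section \ref{sec:2}. The strains of our
solutions will stay near the range of $r_{k_0}$. We may therefore assume that
all derivatives of $F$ of order at least one are bounded.

\section{Preliminaries}
\label{sec:2}
We begin with the virial lemma. The pair energy need not control the rotations
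pointwise, so we mix it with a little of the density $E$.
\begin{lemma}
\label{lem:virial}
Let $\Gamma(k)<I$. There exist $a_0\in(0,a]$ and $\eta_0>0$ with the following
property. Let $\psi\equiv1$, or let $\psi=(1+e^{a_0(t-\Theta(n))})^{-1}$ with
$\|\nabla\Theta-k\|_{l^\infty}\le\eta_0$. Suppose that
$Dy,\dot y,\mathsf d\in C^1([0,t_1];l^2)$ and that
$\mathsf u=(\mathsf r,\mathsf p)=(Dy+\mathsf d,\dot y)$ satisfies
$$\dot{\mathsf p}+D^*F(\mathsf r)=f,\qquad\|\mathsf r\|_{l^\infty}\le\eta_0 .$$
Then
\begin{multline*}
\sum_n\psi|\mathsf u|^2\Big|_{t=t_1}+\int_0^{t_1}\!\sum_n|\dot\psi||\mathsf u|^2dt\\
\lesssim\sum_n\psi(0)\Bigl(|\mathsf u(0)|^2+\sup_t|\mathsf d|^2\Bigr)
+\int_0^{t_1}\!\sum_n\psi|\mathsf u|(|f|+|\dot{\mathsf d}|)\,dt .
\end{multline*}
\end{lemma}
\begin{proof}
Let $\mathcal H=\frac12|\mathsf p|^2+\sum_bV_b(\mathsf r_b)$ and
$\mathcal H_0=\frac12|\mathsf p|^2+\frac12K\mathsf r\cdot\mathsf r$. We omit the
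terms $O(\sum\psi|\mathsf u|(|f|+|\dot{\mathsf d}|))$ below. We have
$$\frac d{dt}\sum_n\psi\mathcal H=-\sum_n|\dot\psi|\mathcal H
-\sum_{n,b}(D_b\psi)\,F_b(\mathsf r_b(n))\cdot\mathsf p(n+b),$$
and $D_b\psi=|\dot\psi|(k\cdot b+O(a_0+\eta_0))$. With
$c=\|\Gamma(k)\|^{1/2}<1$,
$$|(k\cdot b)K_b\mathsf r_b\cdot\mathsf p|\le\frac c2K_b\mathsf r_b\cdot\mathsf r_b
+\frac{(k\cdot b)^2}{2c}K_b\mathsf p\cdot\mathsf p .$$
Summing over $b$ and $n$, we obtain
\begin{equation}
\label{eq:v1}
\frac d{dt}\sum\psi\mathcal H\le-(1-c)\sum|\dot\psi|\mathcal H_0
+C(a_0+\eta_0)\sum|\dot\psi||\mathsf u|^2 .
\end{equation}

Let $N(n)=E(y(n+\cdot))-KDy\cdot Dy(n)$ and $\mathcal H_*=\mathcal H+N/2$. By
(H1), $\mathcal H_*\ge c'|\mathsf u|^2-C|\mathsf d|^2$ with $c'>0$. The identity
$\sum_nN=0$ extends by density to all $y$ with $Dy\in l^2$. Polarizing it
between $y$ and $\psi\dot y$, we get
$|\sum\psi\dot N|\lesssim\sum|\dot\psi||Dy|^\#|\mathsf p|^\#$. Thus every flux
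term for $\mathcal H_*$ contains a factor $\mathsf p$, and
\begin{equation}
\label{eq:v2}
\frac d{dt}\sum\psi\mathcal H_*\le
-\sum|\dot\psi|\Bigl(\frac{c'}2|\mathsf u|^2-C|\mathsf p|^2-C|\mathsf d|^2\Bigr).
\end{equation}
Since $\mathcal H_0\ge\frac12|\mathsf p|^2$, we can add to \eqref{eq:v1} a small
multiple of \eqref{eq:v2} so that the term $C|\mathsf p|^2$ is absorbed. We then
take $a_0$ and $\eta_0$ small and integrate. Finally,
$\int|\dot\psi|dt\le\psi(0)$.
\end{proof}

Next we study the linearized operator. Let $L_0(\theta,\sigma)$ be
$L(\theta,\sigma)$ with $A$ replaced by $K$. On $e^{zs}\C^m$ it acts by the
matrix
$$\mathsf m=\lambda^2-\sum_b4\sinh^2\bigl((zk_0-i\theta)\cdot b/2\bigr)K_b,
\qquad\lambda=z+\sigma .$$
Let $\theta$ be real, $z=a'+i\nu$, $l=a'+\sigma$ and $\xi=\nu k_0-\theta$. Put
$$x_b=2\sinh\frac{a'k_0\cdot b}2\cos\frac{\xi\cdot b}2,\qquad
y_b=2\cosh\frac{a'k_0\cdot b}2\sin\frac{\xi\cdot b}2 .$$
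For a unit vector $y\in\C^m$, let $\kappa_b=K_by\cdot\bar y\ge0$. Since
$$\re\bigl(\bar\lambda(x_b+iy_b)^2\bigr)=|\lambda|^2x_b^2/l-l(y_b-\nu x_b/l)^2,$$
we have
\begin{equation}
\label{eq:sos}
\frac{\re(\bar\lambda\,\mathsf my\cdot\bar y)}{l|\lambda|^2}
=1-\sum_b\frac{x_b^2}{l^2}\kappa_b
+\frac1{|\lambda|^2}\sum_b\Bigl(y_b-\frac{\nu x_b}l\Bigr)^2\kappa_b .
\end{equation}
By (P2), the right hand side is bounded below by a positive constant for
$0<a'\le a$. Hence $L_0:H^2_{a'}\to L^2_{a'}$ is invertible. As $A-K$ decays,
$L(\theta,\sigma)$ is Fredholm of index zero, and it is invertible whenever it
is injective. Its inverse is $O(\sigma^{-2})$ on $L^2_{a'}$ as
$\sigma\to\infty$.

This gives a uniqueness statement from $t=-\infty$. Let
$\varpi=e^{-a(t-k_0\cdot n)-\sigma_0k_0\cdot n}$.
\begin{lemma}
\label{lem:causal}
There exists $\eta_1>0$ with the following property. Suppose that
$\varpi\,\pd_t^j\xi\in L^2((-\infty,0)\times\Z^d)$ for $j\le2$ and that
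$|\cL\xi|\le\eta_1|\xi|^\#$ for $t<0$. Then $\xi=0$ for $t<0$.
\end{lemma}
\begin{proof}
Let $s=t-k_0\cdot n$ and $a'=a-\sigma_0$, so that
$\varpi=e^{-\sigma_0t-a's}$. By (P3) and the Fourier transform in $n$ at fixed
$s$, the operator $\cL$ is invertible on the $L^2$-space with weight
$e^{-\sigma t-a's}$, uniformly in $\sigma\ge\sigma_0$. For $f$ with compact
support in time, $\cL^{-1}f$ is analytic in complex $\sigma$ and independent of
$\im\sigma$. So it is independent of $\sigma$. Letting $\sigma\to\infty$, we see
that $\cL^{-1}f$ vanishes for $t<0$ if $f$ does.

Extend $\xi$ to an $H^2$-function vanishing for $t>1$. Then
$\xi=\cL^{-1}(1_{t<0}\cL\xi)$ for $t<0$. Hence the weighted norm of $\xi$ on
$t<0$ is at most $C\eta_1$ times itself.
\end{proof}

The range of $L(0)$ is $\{f:\la f,Q'\ra=0\}$. Therefore
\begin{equation}
\label{eq:border}
(\xi,c)\mapsto(L(\theta)\xi+c\zeta,\la\xi,\zeta\ra)
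\end{equation}
is invertible for $\theta$ near $0$, and \eqref{eq:Delta} is well defined. For
$\gamma:\Z^d\to\R$ put
$$Z_1\gamma=-\gamma Q'+\nabla\gamma\cdot\pd_kQ .$$
If $\gamma$ is affine, then $Z_1\gamma$ is a derivative of the family of plane
waves, and $\cL Z_1\gamma=0$. So the symbol $Z_1(\theta)$ satisfies
$L(\theta)Z_1(\theta)=O(|\theta|^2)$ and $\la Z_1(\theta),\zeta\ra=-1$. It
follows that $Z-Z_1$ and $\Delta$ are $O(|\theta|^2)$. Together with
$\Delta(-\bar\theta)=\overline{\Delta(\theta)}$, this gives \eqref{eq:Dexp}.

\begin{lemma}
\label{lem:diss}
If $\Delta$ is dissipative, then $|\Delta(\vartheta)|\gtrsim|\vartheta|^3$ for
small $\vartheta=\theta-i\sigma k_0$ with $\theta\in\R^d$ and $\sigma\ge0$.
Dissipativity and this estimate persist uniformly under small analytic
perturbations of the form \eqref{eq:Dexp}.
\end{lemma}
\begin{proof}
We have
$\Delta_2(\vartheta)=\Delta_2(\theta)+\sigma^2g\cdot k_0+2i\sigma g\cdot\theta$.
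This vanishes only if $\sigma=0$ and $\Delta_2(\theta)=0$. Outside a conic
neighborhood of that set, $|\Delta|\gtrsim|\vartheta|^2$. Inside it,
$$\im\Delta(\vartheta)=2\sigma g\cdot\theta+\Delta_3(\theta)
+O(\sigma|\theta|^2+|\theta|^4).$$
The first two terms have the same sign, and their sizes are $\sigma|\theta|$ and
$|\theta|^3$.
\end{proof}

From now on $\Delta$ is dissipative. In the other case one changes the sign of
the operator $P$ defined below. For large $C_0$, the form
$\tilde\Delta_3=\Delta_3-C_0(g\cdot\theta)\Delta_2$ satisfies
$(g\cdot\theta)\tilde\Delta_3>0$ on $\{\Delta_2\le0\}\setminus\{0\}$. Let $P$ be
the real finite difference operator with symbol
$$P(\theta)=\Delta_2(\sin\theta)+i\tilde\Delta_3(\sin\theta)
+\Bigl(\sum_j(1-\cos\theta_j)\Bigr)^2,\qquad\sin\theta=(\sin\theta_j)_j .$$
If $\theta\in\T^d\setminus\{0\}$ and $\re P(\theta)=0$, then
$\Delta_2(\sin\theta)<0$, and so $\im P(\theta)\neq0$. Thus $P$ has no zero on
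$\T^d\setminus\{0\}$. Moreover $P=(1-iC_0g\cdot\theta)\Delta+O(|\theta|^4)$, so
$P$ is dissipative.

Let $\sigma_0$ be small. By Lemma \ref{lem:diss}, (P3) and compactness, both
$P(\vartheta)$ and $L(\vartheta)$ are invertible on
$$\Sigma=\{\vartheta=\theta-i\sigma k_0:\theta\in\T^d,\ 0\le\sigma\le\sigma_0\}\setminus\{0\}.$$
In particular $P$ is invertible on $\tilde l^2$. In the next lemma, functions are
written in the variables $(s,n)$ with $s=t-k_0\cdot n$.
\begin{lemma}
\label{lem:linear}
There are bounded operators $\Phi_0:\tilde Y\to\tilde l^2$ and
$\Phi_1:\tilde Y\to\tilde X$, and a linear map $\Phi_2$ from $d\times d$
matrices to $H^2_a$, with the following properties.
\begin{itemize}
\item[(i)] Let $\cN\in\tilde Y$ and $\gamma\in\tilde l^2$ satisfy
$P\gamma=\la\cN,Q'\ra+\Phi_0\cN$. Let $\phi=\Phi_1\cN+\Phi_2\nabla^2\gamma$. Then
$\cL(Z_1\gamma+\phi)=\cN$.
\item[(ii)] If $\cN\in Y\cap\tilde Y$, then $\Phi_0\cN=\nabla^*f_1$ for some
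$f_1$, and $\|f_1\|_{l^2}+\|\Phi_1\cN\|_X\lesssim\|\cN\|_Y$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $\Phi_2$ so that the symbol $Z_2$ of $\Phi_2\nabla^2$ satisfies
$Z=Z_1+Z_2+O(|\vartheta|^3)$. For $\vartheta\in\Sigma$ put
$\ell f=-\la L(\vartheta)^{-1}f,\zeta\ra$ and
$$\Phi_0f=P\ell f-\la f,Q'\ra,\qquad\Phi_1f=L^{-1}f-(Z_1+Z_2)\ell f .$$
These symbols are analytic near $\Sigma$. Part (i) is their definition, because
$P$ is invertible on $\tilde l^2$.

Near $0$, let $(\xi,c)$ be the preimage of $(f,0)$ under \eqref{eq:border}. Then
$$c=\la f,Q'\ra+O(|\vartheta|\|f\|),\qquad L^{-1}f=\xi+cZ/\Delta,\qquad\ell f=c/\Delta .$$
By Lemma \ref{lem:diss}, $(Z-Z_1-Z_2)/\Delta=O(1)$ and
$P/\Delta=1+O(|\vartheta|)$. Hence $\Phi_1$ is bounded on $\Sigma$ and
$\Phi_0=O(|\vartheta|)$.

The integral of $\Phi_j(\vartheta)e^{i\vartheta\cdot n}$ over
$\T^d-i\sigma k_0$ is analytic in $\sigma$ and unchanged by real translations of
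the torus. So it is independent of $\sigma\in(0,\sigma_0]$. By dominated
convergence it has the same value at $\sigma=0$. Thus the operators on
$\tilde Y$ and on $Y$ have the same convolution kernels, and Plancherel's
theorem gives (ii).
\end{proof}

The last lemma of this section treats the nonlinear equation for the arrival
time. It also fixes $\sigma_0$.
\begin{lemma}
\label{lem:scalar}
If $\sigma_0$ is small, there exist $\eta_2>0$ and $C$ with the following
properties. Let $\cB\in C^2(\R^d)$ satisfy $\cB(0)=0$, $\cB'(0)=0$ and
$|\cB''|\le\eta_2$, and let $f\in\tilde l^2$. Then
\begin{equation}
\label{eq:scalar}
P\gamma+\nabla^*\cB'(\nabla\gamma)=f
\end{equation}
has a unique solution in $\tilde l^2$, and
$\|\gamma\|_{\tilde l^2}\le C\|f\|_{\tilde l^2}$.

Suppose moreover that $f=\nabla^*f_1+f_0$. Let
$\|\nabla\Theta-k_0\|_{l^\infty}\le\eta_2$, and let
$\Theta(n)\ge k_0\cdot n/2-1$ whenever $k_0\cdot n\ge0$. Then $\beta=\nabla\gamma$
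satisfies
\begin{equation}
\label{eq:scalarest}
\|\nabla\beta\|_{l^2}+\|\beta\|_S+\sup_{\tau\in\R}\|e^{-\sigma_0|\Theta-\tau|}\beta\|_{l^2}
\le C(\|f_1\|_{l^2}+\|f_0\|_*).
\end{equation}
\end{lemma}
\begin{proof}
For small $\eta_2$, the first assertion follows from the contraction principle.

Let $\pd_j$ be the centered difference, with symbol $i\sin\theta_j$, and let
$\mathsf M=g\cdot\pd+C_1P$. For large $C_1$,
\begin{equation}
\label{eq:MP}
\re\overline{\mathsf M(\theta)}P(\theta)
=(g\cdot\sin\theta)\tilde\Delta_3(\sin\theta)+C_1|P(\theta)|^2
\gtrsim|\theta|^4\quad\text{on $\T^d$.}
\end{equation}
Indeed, near $0$ the first term is $\gtrsim|\theta|^4$ near the cone
$\Delta_2=0$, and $|P|\gtrsim|\theta|^2$ away from the cone. Away from $0$ we use
$P\ne0$.

Put $\psi=(1+e^{2\sigma_0(\Theta-\tau)})^{-1}$ and
$\psi_1=2\sigma_0\psi(1-\psi)$. Then
$\nabla\psi=-\psi_1(k_0+O(\sigma_0+\eta_2))$. Let
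$$I=\sum\psi_1|\beta|^2,\qquad J=\sum\psi|\nabla\beta|^2 .$$
We first take $\Theta=k_0\cdot n$, so that all sums converge because
$\gamma\in\tilde l^2$. We multiply \eqref{eq:scalar} by $\psi\mathsf M\gamma$ and
sum. We write $\approx$ for equality up to $O(\sigma_0^{1/2}+\eta_2)(I+J)$. For
example, $\sum\psi_1|\beta|^\#|\nabla\beta|^\#\approx0$.

The second order part of $P$ is $-G\pd\cdot\pd$. Summation by parts gives
$$-\sum\psi(g\cdot\pd\gamma)(G\pd\cdot\pd\gamma)\approx
\sum\psi_1\Bigl\{(g\cdot\beta)^2+\frac12(g\cdot k_0)G\beta\cdot\beta\Bigr\}\gtrsim I .$$
For the last inequality, write $\beta=ck_0+\beta'$ with $g\cdot\beta'=0$. The
expression in braces is then
$\frac12c^2(g\cdot k_0)^2+\frac12(g\cdot k_0)\Delta_2(\beta')$.

After one summation by parts, the rest of $\sum\psi\,\mathsf M\gamma\,P\gamma$ is
$\approx\sum\psi\mathcal Q(\nabla\beta)$. Here $\mathcal Q$ is a translation
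invariant quadratic form of finite range. By \eqref{eq:MP},
$\sum\mathcal Q(\nabla y)\gtrsim\|\nabla y\|_{l^2}^2$ when $y$ is a gradient. The
Helmholtz decomposition in Fourier variables gives
$$\sum\mathcal Q(\nabla y)\ge c\|\nabla y\|_{l^2}^2-C\|\curl y\|_{l^2}^2$$
for every vector field $y\in l^2$, with $c>0$. Take $y=\psi^{1/2}\beta$. Then
$\|\curl y\|_{l^2}^2\lesssim\sigma_0I$, and so
$\sum\psi\mathcal Q(\nabla\beta)\ge cJ$ up to the permitted errors.

For the nonlinear term, we have $\sum\psi P\gamma\,\nabla^*\cB'(\beta)=O(\eta_2J)$.
Also
$$\pd_j\beta\cdot\cB'(\beta)=\pd_j\cB(\beta)+O\bigl(\eta_2(|\nabla\beta|^\#)^2\bigr).$$
Hence
$$\sum\psi(g\cdot\pd\gamma)\nabla^*\cB'(\beta)\approx\sum\psi\,(g\cdot\pd\beta)\cdot\cB'(\beta)
\approx\sum\psi\,g\cdot\pd\cB(\beta)\approx0 .$$

We fix $\sigma_0$, then $\eta_2$, so small that the errors are absorbed. After a
summation by parts in the term with $f_1$, we obtain
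\begin{equation}
\label{eq:IJ}
I(\tau)+J(\tau)\lesssim\|f_1\|_{l^2}^2+\|\psi\beta\|_S\|f_0\|_* .
\end{equation}
We have $\|\psi\beta\|_S^2\lesssim\sup_{\tau'\le\tau}I(\tau')$, and this supremum
is finite since $\gamma\in\tilde l^2$. So we can absorb the last term and let
$\tau\to\infty$. This bounds the first two terms of \eqref{eq:scalarest}.

For general $\Theta$, the sums converge by the bound on $\|\beta\|_S$ and the
fact that $\gamma\in\tilde l^2$. Thus \eqref{eq:IJ} holds again, and it bounds
the third term.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}
\label{sec:3}
Let $q^0=Q(t-k_0\cdot n)$. Let $v$ be the solution to \eqref{eq:lattice} with the
same initial data as $q-q^0$, and put
$$u_1=(h,\pi)=1_{t>0}(Dv,\dot v).$$
Lemma \ref{lem:virial} with $\psi\equiv1$ and a continuity argument give
$\sup_t\|u_1\|_{l^2}\lesssim\delta$. We will construct the function that equals
$q^0$ for $t\le0$ and $q-v$ for $t\ge0$, for all times at once.

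We choose a small $\eta$, then a large $R$, and then $\delta$ with
$R\delta\ll\eta$. Implicit constants are independent of these three numbers. Let
$\cK$ be the set of real pairs $(\gamma,\phi)$ such that, with
$\beta=\nabla\gamma$,
\begin{equation}
\label{eq:K}
\|\beta\|_S+\|\nabla\beta\|_{l^2}+\|\phi\|_X+\|\gamma\|_{\tilde l^2}+\|\phi\|_{\tilde X}\le R\delta .
\end{equation}
Summing $\beta$ along a path from $\{k_0\cdot n\le0\}$, we see that
\begin{equation}
\label{eq:gamma}
|\gamma(n)|\lesssim R\delta\,(1+(k_0\cdot n)_+).
\end{equation}
For $(\gamma,\phi)\in\cK$ put $T=k_0\cdot n+\gamma$, $k=k_0+\beta$ and
$s=t-T(n)$. Let
$$U=Q_{k(n)}(s),\quad r=DU,\quad\rho=r_{k(n)}(s),\quad\mathsf d=r-\rho,\quad
\varphi(t,n)=\phi(s,n).$$
The operators $D$ and $D^*$ always act at fixed $t$, while norms in $L^2_a$ refer
to $s$. The function $U$ is an exact solution wherever $\beta$ is locally
constant. So (P1) gives
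\begin{equation}
\label{eq:app}
\begin{gathered}
|\mathsf d|\lesssim|\nabla\beta|^\#\min(1,e^{4as}),\\
|\dot{\mathsf d}|+|\ddot U+D^*F(\rho)|+|\dot{\mathcal R}|\lesssim|\nabla\beta|^\#e^{-4a|s|},
\end{gathered}
\end{equation}
where $\mathcal R=\ddot U+D^*F(r)$.

Let $\mathsf h(n)^2=\int e^{-4a|s|}|u_1|^2dt$. We apply Lemma \ref{lem:virial} to
$v$ with $\Theta=T$ and obtain
\begin{equation}
\label{eq:h}
\|\mathsf h\|_{l^2}+\|\mathsf h\|_{\tilde l^2}\lesssim\delta .
\end{equation}
For the second norm we used that $s\ge|k_0\cdot n|-1$ if $t\ge0$ and
$k_0\cdot n\le0$.

The weighted norm does not control $D\varphi$ far behind the front, so we
truncate. Let $\chi$ be the radial retraction of $\R^m$ onto the ball of radius
$\eta$, applied to each bond. Put
$$\mathcal F(x)=F(r+h+\chi(x-r))+F'(r)\bigl(x-r-\chi(x-r)\bigr)-F(h).$$
Then $\mathcal F(x)=F(x+h)-F(h)$ if $|x-r|\le\eta$. Define
\begin{gather*}
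w=U+\varphi,\qquad\cE=\ddot w+D^*\mathcal F(Dw),\\
\cN=\cL(Z_1\gamma+\phi)-\cE-\la\cE,Q_{k(n)}'-Q'\ra\zeta .
\end{gather*}
Here $\cE$ is regarded as a function of $(s,n)$, and $\cL$ acts on such
functions as in Lemma \ref{lem:linear}. Since $\beta$ is small,
$\cL(Z_1\gamma+\phi)=\cN$ implies $\cE=0$. The last term of $\cN$ is chosen so
that
\begin{equation}
\label{eq:work}
\la\cN,Q'\ra=\la\cL(Z_1\gamma+\phi),Q'\ra-\int_\R\cE\cdot\dot U\,dt .
\end{equation}

The action of a plane wave is
$$\mathcal A(k)=\int\Bigl(\frac12|Q_k'|^2-\sum_bV_b(r_{k,b})\Bigr)ds .$$
By the equation for $Q_k$,
\begin{equation}
\label{eq:action}
\mathcal A'(k)=\sum_bb\int F_b(r_{k,b}(s))\cdot Q_k'(s-k\cdot b)\,ds .
\end{equation}
Subtract from $\mathcal A(k_0+\beta)$ its Taylor polynomial of degree two, and
multiply by a smooth cutoff at scale $\eta$ that equals $1$ for
$|\beta|\le\eta$. Call the result $\cB(\beta)$. Then $|\cB''|\lesssim\eta$.
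\begin{lemma}
\label{lem:N}
For $(\gamma,\phi)\in\cK$ we can write
$\la\cN,Q'\ra+\nabla^*\cB'(\beta)=\nabla^*f_1+f_0$, and
$$\|\cN\|_Y+\|\cN\|_{\tilde Y}+\|f_1\|_{l^2}+\|f_0\|_*\lesssim\delta+\eta R\delta .$$
\end{lemma}
\begin{proof}
Let $\mathsf y(n)=|\nabla\beta(n)|+\|\phi(\cdot,n)\|_{H^2_a}$. We have
$$\cE=\mathcal R+\bigl(\ddot\varphi+D^*F'(r)D\varphi\bigr)+D^*\mathcal G,$$
where
$\mathcal G=F(r+h+\chi(D\varphi))-F(r)-F(h)-F'(r)\chi(D\varphi)$. Taylor's formula
gives
\begin{equation}
\label{eq:G}
|\mathcal G|\lesssim\eta|D\varphi|+|r||h|,\qquad
|\mathcal G-(F'(r)-K)h|\lesssim|D\varphi|^2+|h|^2 .
\end{equation}

The function $\mathcal R(\cdot,n)\in L^2_a$ depends smoothly on the values of
$\beta$ near $n$, and it vanishes when these values coincide. Its linearization
is $\cL Z_1\gamma$. So it differs from $\cL Z_1\gamma$ by
$O(|\beta|^\#|\nabla\beta|^\#)$. In the variable $s$,
$$D_b\varphi=\phi(s-k_0\cdot b-D_b\gamma,n+b)-\phi(s,n).$$
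Hence the second term of $\cE$ differs from $\cL\phi$ by
$O(|\beta|^\#\mathsf y^\#)$ in $L^2_a$. With \eqref{eq:app} and \eqref{eq:G}, we
get
$$\|\cN(\cdot,n)\|_{L^2_a}\lesssim\eta\,\mathsf y^\#+\mathsf h^\#.$$
The bounds on $\cN$ follow from \eqref{eq:K} and \eqref{eq:h}.

Now we compute the integral in \eqref{eq:work}. We use the product rule
\begin{equation}
\label{eq:product}
y\cdot D^*f=Dy\cdot f+\sum_bD_b^*\bigl(f_b\cdot y(\cdot+b)\bigr).
\end{equation}
We also write $D_b^*=\sum_jD_{e_j}^*C_{bj}$, where $C_{bj}$ is a finite linear
combination of shifts with $C_{bj}1=b_j$. By \eqref{eq:product},
$$\int\mathcal R\cdot\dot U\,dt=\nabla^*J^0+\sum_bV_b(r_b|_{t=\infty}),\qquad
J^0_j=\sum_bC_{bj}\int F_b(r_b)\cdot\dot U(\cdot+b)\,dt .$$
The sum of the $V_b$ is $O((\mathsf y^\#)^2)$ by \eqref{eq:app}. The flux $J^0$
is a smooth function of the nearby values of $\beta$. By \eqref{eq:action}, it
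equals $\mathcal A'(k_0+\beta)$ when these values coincide. Therefore
$$J^0=\mathcal A'(k_0)+J^0_{\rm lin}+\cB'(\beta)+O(|\beta|^\#\mathsf y^\#),$$
where $J^0_{\rm lin}$ is linear in $\beta$.

Applying \eqref{eq:product} twice and integrating by parts in $t$, we get
\begin{gather*}
\int(\ddot\varphi+D^*F'(r)D\varphi)\cdot\dot U\,dt=\nabla^*J^1+\int\varphi\cdot\dot{\mathcal R}\,dt,\\
J^1_j=\sum_bC_{bj}\int\bigl\{F_b'(r_b)D_b\varphi\cdot\dot U(\cdot+b)
-F_b'(r_b)\dot r_b\cdot\varphi(\cdot+b)\bigr\}dt .
\end{gather*}
The integral of $\varphi\cdot\dot{\mathcal R}$ is $O((\mathsf y^\#)^2)$. Also
$J^1=J^1_{\rm lin}+O(|\beta|^\#\mathsf y^\#)$, where $J^1_{\rm lin}$ is the value
of $J^1$ for $\beta=0$. Linearizing the two identities at $(\gamma,\phi)=0$ gives
$$\la\cL(Z_1\gamma+\phi),Q'\ra=\nabla^*(J^0_{\rm lin}+J^1_{\rm lin}).$$

It remains to treat $\mathcal G$. We write $\simeq$ for equality up to terms
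$\nabla^*f_1+f_0$ with
$$|f_1|\lesssim\mathsf h^\#,\qquad
|f_0|\lesssim(\mathsf y^\#+\mathsf h^\#)^2+e^{-4a|T|}|u_1(0+)| .$$
By \eqref{eq:G}, \eqref{eq:product} and \eqref{eq:app},
$$\int D^*\mathcal G\cdot\dot U\,dt\simeq\int_0^\infty\pd_tF(\rho)\cdot h\,dt
-\int_0^\infty D\dot U\cdot Kh\,dt .$$
For $t>0$ we have $\dot h=D\pi$ and $\dot\pi=-D^*F(h)$. Hence
\begin{align*}
\int_0^\infty\pd_tF(\rho)\cdot h\,dt&\simeq-\int_0^\infty F(\rho)\cdot D\pi\,dt
\simeq\int_0^\infty\ddot U\cdot\pi\,dt\\
&\simeq\int_0^\infty\dot U\cdot D^*F(h)\,dt\simeq\int_0^\infty D\dot U\cdot Kh\,dt .
\end{align*}
Thus $\int D^*\mathcal G\cdot\dot U\,dt\simeq0$.

We insert these formulas into \eqref{eq:work}. The quadratic part of $f_0$ is
$O((R\delta)^2)$ in $l^1$. The part coming from $t=0$ is $O(\delta)$ in
$\|\cdot\|_*$, because $|T|\ge|k_0\cdot n|/2-1$ by \eqref{eq:gamma}. This proves
the lemma.
\end{proof}

\begin{proposition}
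\label{prop:fix}
There exists $(\gamma,\phi)\in\cK$ with $\cE=0$. Moreover $\gamma$ solves
\eqref{eq:scalar} with $f=\nabla^*f_1+f_0\in\tilde l^2$ and
$\|f_1\|_{l^2}+\|f_0\|_*\lesssim R\delta$.
\end{proposition}
\begin{proof}
Given $(\bar\gamma,\bar\phi)\in\cK$, with the associated $\bar\cN$, define
$(\gamma,\phi)$ by
\begin{gather*}
P\gamma+\nabla^*\cB'(\nabla\gamma)=\la\bar\cN,Q'\ra+\nabla^*\cB'(\nabla\bar\gamma)+\Phi_0\bar\cN,\\
\phi=\Phi_1\bar\cN+\Phi_2\nabla^2\gamma .
\end{gather*}
By Lemmas \ref{lem:linear}, \ref{lem:scalar} and \ref{lem:N}, the left hand side
of \eqref{eq:K} is at most $C_2(\delta+\eta R\delta)$. We take
$\eta\le1/(2C_2)$ and $R=2C_2$. Then the map sends $\cK$ into itself.

The set $\cK$ is convex, and it is compact and metrizable in the weak topology
of $\tilde l^2\times\tilde X$. Let $(\bar\gamma_j,\bar\phi_j)$ converge weakly.
Then $\bar\gamma_j(n)$ converges, and $\bar\phi_j(\cdot,n)$ converges in
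$C^1_{\rm loc}$, for each $n$. So $\bar\cN_j(\cdot,n)$ converges in the sense of
distributions. Being bounded, $\bar\cN_j$ converges weakly in $\tilde Y$. Any
weak limit point of $\gamma_j$ solves the limiting equation, whose solution is
unique. Thus the map is weakly continuous.

By the Schauder--Tychonoff theorem it has a fixed point. There the two terms
with $\cB'$ cancel, and Lemma \ref{lem:linear} (i) gives
$\cL(Z_1\gamma+\phi)=\cN$. Hence $\cE=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $(\gamma,\phi)$ be as in Proposition \ref{prop:fix}. From now on $R$ is
fixed, and implicit constants may depend on it. The function $w$ solves
\begin{equation}
\label{eq:w}
\ddot w+D^*\mathcal F(Dw)=0 .
\end{equation}

\emph{Step 1: $w=q^0$ for $t\le0$.} Let $t\le0$. If $k_0\cdot n\le1$, then
$|\gamma|\lesssim\delta$. If $k_0\cdot n>1$, then
$|\gamma|\lesssim\delta\,k_0\cdot n\le\delta|t-k_0\cdot n|$. With (P1), this gives
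$\|Dq^0-r\|_{l^\infty}\lesssim\delta$. So $q^0$ also solves \eqref{eq:w} for
$t\le0$.

The map $x\mapsto\mathcal F(x)-F'(r)x$ has Lipschitz constant $O(\eta)$ for
$t<0$. Hence $\xi=w-q^0$ satisfies $|\cL\xi|\lesssim\eta|\xi|^\#$.

We check the integrability required in Lemma \ref{lem:causal}. The bounds on
$\gamma$ just stated give
$$|U-q^0|\lesssim|\gamma|^\#\min(1,e^{2a(t-k_0\cdot n)}),$$
and likewise for the time derivatives. This suffices because
$\gamma\in\tilde l^2$. For $\varphi$, we use $\phi\in\tilde X$ where
$k_0\cdot n\le1$. Where $k_0\cdot n>1$, we use $\phi\in X$ and
$a|\gamma|\le\sigma_0k_0\cdot n$. So $\xi=0$ for $t\le0$.

\emph{Step 2: orbital stability.} Since $F$ is Lipschitz, $q$ is global and
$u(t)-u_{k_0}(t-k_0\cdot n)$ is $C^1$ with values in $l^2$. Let
$$\mathsf u=(\mathsf r,\mathsf p)=u-(\rho,\dot U)=\bigl(D(q-U)+\mathsf d,\pd_t(q-U)\bigr).$$
Since $\gamma\in\tilde l^2$, the function $\mathsf u$ is also $C^1$ with values
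in $l^2$, and $\|\mathsf u(0)\|_{l^2}\lesssim\delta$.

Let $[0,t_1]$ be an interval on which $\|D(q-v)-r\|_{l^\infty}\le\eta$. On it,
$q-v$ solves \eqref{eq:w} with the same data as $w$. Both functions grow at most
exponentially in $n$. So Gronwall's inequality gives $q-v=w$, and therefore
$$\mathsf u=u_1+(D\varphi+\mathsf d,\dot\varphi).$$
By \eqref{eq:app},
$$|\dot{\mathsf p}+D^*F(\mathsf r)|+|\dot{\mathsf d}|\lesssim
e^{-4a|s|}(|\mathsf u|^\#+|\nabla\beta|^\#).$$
By \eqref{eq:K} and \eqref{eq:h}, we have
\begin{equation}
\label{eq:integrable}
\int_0^{t_1}\sum_ne^{-4a|s|}(|\mathsf u|^2+|\nabla\beta|^2)\,dt\lesssim\delta^2,\qquad
\sum_n\sup_t|\mathsf d|^2\lesssim\delta^2 .
\end{equation}
Lemma \ref{lem:virial} with $\psi\equiv1$ now gives
$\|\mathsf u\|_{l^2}\lesssim\delta$ on $[0,t_1]$. Consequently
$$\|D(q-v)-r\|_{l^\infty}=\|\mathsf r-h-\mathsf d\|_{l^\infty}\lesssim\delta\ll\eta .$$
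By continuity, $t_1$ can be taken arbitrarily large.

We also have
\begin{equation}
\label{eq:ampl}
\|u_{k(n)}(t-T)-u_{k_0}(t-T)\|_{l^2}\lesssim\|e^{-\sigma_0|T-t|}\beta\|_{l^2}.
\end{equation}
The right hand side is $O(\delta)$ by \eqref{eq:scalarest} with $\Theta=T$. This
proves \eqref{eq:orb}.

The bound in \eqref{eq:mod} is contained in \eqref{eq:K}. Suppose that
$|\beta(n_j)|\ge c>0$ with $|n_j|\to\infty$. Since $\nabla\beta\in l^2$, we then
have $|\beta|\ge c/2$ on balls of arbitrarily large radius $N$. Such a ball has
about $N^d$ points and meets $O(N)$ slabs. This contradicts
$\|\beta\|_S<\infty$, because $d\ge2$.

\emph{Step 3: asymptotic stability.} Let $\varsigma_0<\varsigma'<\varsigma$, so
that $\Gamma(k_0/\varsigma')<I$. We apply Lemma \ref{lem:virial} to $\mathsf u$
with
$$\Theta(n)=\bigl(k_0\cdot n-(\varsigma-\varsigma')t_1\bigr)/\varsigma'.$$
Then $\psi(t_1,n)\ge1/2$ for $k_0\cdot n\ge\varsigma t_1$. Moreover $\psi\to0$
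pointwise in $(t,n)$ as $t_1\to\infty$. By \eqref{eq:integrable} and dominated
convergence, the right hand side in the lemma tends to $0$. This is
\eqref{eq:asym}.

Finally, let $d\ge3$. We show that the right hand side of \eqref{eq:ampl} tends
to $0$. Interpolate $\beta$ to $\R^d$ and apply the Gagliardo--Nirenberg
inequality on the hyperplanes normal to $k_0$. This gives
$\beta\in l^{2+4/(d-1)}\subset l^4$, so $\cB'(\beta)\in l^2$. Thus
$P\gamma=\nabla^*f_1'+f_0$ with $f_1'\in l^2$ and $\|f_0\|_*<\infty$.

We approximate $f_1'$ and $f_0$ in these norms by finitely supported sequences.
The approximation of $f_0$ can be given sum zero, because some slab is infinite.
By \eqref{eq:scalarest} with $\cB=0$, the errors contribute arbitrarily little,
uniformly in $t$. For finitely supported $f$ with sum zero, the transform of
$\nabla P^{-1}f$ is $O(|\vartheta|^{-1})$ on $\Sigma$. Since $d\ge3$, this gives
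$\nabla P^{-1}f\in l^2$, and its contribution tends to $0$ as $t\to\infty$. The
proof of Theorem \ref{thm:1} is complete.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}
\label{sec:4}
We reduce both existence and spectral stability to the KP-II limit. This follows
the approach of \cite{FP} for the chain.

Let $\Omega(k)$ be the largest eigenvalue of $\Gamma(k)$. It is analytic near
$k_*$ and homogeneous of degree two, and $\Omega(k_0)=1-\mu\eps^2$. Since
$\Omega(k)\ge\Gamma(k)\be\cdot\be$ with equality at $k_*$, its Hessian at $k_*$
is positive definite by (H1). We use the variables
\begin{equation}
\label{eq:scale}
z=\eps\omega,\quad x=\eps s,\quad\theta=-i\eps^3\Lambda k_0+\eps^2\theta_\perp,
\quad\Omega'(k_*)\cdot\theta_\perp=0,
\end{equation}
and put
$$\mathsf q=\tfrac12\Omega''(k_*)\theta_\perp\cdot\theta_\perp,\qquad
\mathsf P(\omega)=\mu(\omega^2-\omega^4)+2\Lambda\omega+\mathsf q .$$
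If $\re\Lambda\ge0$, $\mathsf q\ge0$ and $\omega=\mathfrak a+iy$ with
$\mathfrak a>0$, then
\begin{equation}
\label{eq:reP}
\re\bigl(\mathsf P(\omega)/\omega\bigr)=\mu\mathfrak a(1-\mathfrak a^2+3y^2)
+2\re\Lambda+\mathsf q\mathfrak a/|\omega|^2 .
\end{equation}
\begin{lemma}
\label{lem:symbol}
Let $\sigma=0$. As $\eps\to0$,
$$\eps^2z^2\mathsf m^{-1}\to\frac{\omega^2}{\mathsf P(\omega)}\,\be\otimes\be,\qquad
|\eps^2z^2\mathsf m^{-1}|\lesssim\frac1{1+|\omega|^2}+\eps^2,$$
uniformly in each of the following cases.
\begin{itemize}
\item[(i)] $\theta=0$ and $|\re\omega|\le1/2$.
\item[(ii)] $1/16\le\re\omega\le1/4$. The pair $(\Lambda,\theta_\perp)$ is either
small and complex, or bounded with $\re\Lambda\ge0$ and $\theta_\perp$ real.
\end{itemize}
\end{lemma}
\begin{proof}
In both cases $|\mathsf P(\omega)/\omega^2|\gtrsim1+|\omega|^2$, by
\eqref{eq:reP} in case (ii). Let $\tilde k=k_0-i\theta/z$. For small $|z|$,
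$$\mathsf m/z^2=I-\Gamma(\tilde k)-\frac{z^2}{12}\sum_b(\tilde k\cdot b)^4K_b+O(|z|^4).$$
This matrix has exactly one small eigenvalue, namely
\begin{equation}
\label{eq:eig}
1-\Omega(\tilde k)-\mu z^2+O(\eps|z|^2+|z|^4)
=\eps^2\frac{\mathsf P(\omega)}{\omega^2}+O(\eps^3+\eps|z|^2+|z|^4).
\end{equation}
Its eigenprojection is $\be\otimes\be+O(\eps+|z|^2)$. This gives the claims for
$|z|\le z_0$, if $z_0$ is small.

For $|z|\ge z_0$, the matrix $\mathsf m/z^2$ differs by $O(\eps)$ from
$I-\sum_b4\nu^{-2}\sin^2(\nu k_0\cdot b/2)K_b$, where $\nu=\im z$. The latter is
uniformly positive definite. So $\eps^2z^2\mathsf m^{-1}=O(\eps^2)$ there, and
the limit is also $O(\eps^2)$.
\end{proof}

\begin{lemma}
\label{lem:exist}
For small $\eps$, there is a wave satisfying {\rm(P1)} and {\rm(P2)} with
$a=\eps/8$. Moreover $\eps^{-2}Q'(x/\eps)\to f_*(x)\be$ uniformly, where
$f_*=-\frac{3\mu}\alpha\sech^2(x/2)$.
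\end{lemma}
\begin{proof}
Let $I_b$ be the multiplier $2\sinh(zk\cdot b/2)/z$. Integrating the equation for
the profile once, we get
\begin{equation}
\label{eq:profile}
Q_k'+\sum_bI_bF_b(-I_bQ_k')=0 .
\end{equation}
Let $k=k_0$, $Q'=\eps^2f(x)$ and $N_b(r)=F_b(r)-K_br$. At $\theta=\sigma=0$ we
have $\mathsf m/z^2=I-\sum I_b^2K_b$. So \eqref{eq:profile} becomes
$$f=\mathcal T_\eps(f):=-\sum_b\eps^2z^2\mathsf m^{-1}I_b\,\eps^{-4}N_b(-\eps^2I_bf).$$

We work with even functions $f$ such that $\cosh(x/2)f\in H^1$, and all Sobolev
spaces below carry this weight. By Lemma \ref{lem:symbol} (i), the operator
$\eps^2z^2\mathsf m^{-1}I_b$ converges in norm on $H^1$ and is uniformly bounded
from $L^2$ to $H^1$. Also $I_b\to k_*\cdot b$ in norm from $H^1$ to $L^2$. Hence
$\mathcal T_\eps$ converges in $C^1$ on bounded sets to
$$\mathcal T_0(f)=-\frac1{2\mu}(1-\pd_x^2)^{-1}\sum_b(k_*\cdot b)^3V_b'''(0)[\be,f,f]\,\be .$$
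This map has the fixed point $f_*\be$. The operator $I-\mathcal T_0'(f_*\be)$ is
invertible, because $1-\pd_x^2-3\sech^2(x/2)$ has no even zero mode. The implicit
function theorem gives a fixed point of $\mathcal T_\eps$ near $f_*\be$.

Now fix $\eps$. The operator $I_b$ gains one derivative. So the solution lies in
every $H^j$, the linearization of \eqref{eq:profile} is invertible on the even
functions of every $H^j$, and \eqref{eq:profile} is $C^1$ in $(Q_k',k)$ on these
spaces. The implicit function theorem gives a $C^1$-family in every $H^j$.
Differentiating the equation repeatedly shows that the family is smooth. This
proves (P1).

The largest eigenvalue of $a^{-2}\sum4\sinh^2(ak_0\cdot b/2)K_b$ is
$1-\mu\eps^2+\mu a^2+O(\eps^4)<1$. This proves (P2).
\end{proof}

We have $A-K=\eps^2\mathsf a$, where
$\mathsf a_b\to-(k_*\cdot b)f_*V_b'''(0)[\be,\cdot,\cdot]$ uniformly in $x$. The
operator $L=L_0+D_\theta^*\eps^2\mathsf aD_\theta$ is invertible if and only if
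$$\mathcal I_\eps=I+\eps^2\mathsf R\,\mathsf a,\qquad\mathsf R=D_\theta L_0^{-1}D_\theta^*,$$
is invertible. Here $\mathsf R$ is a Fourier multiplier. The next lemma shows
that $\eps^2\mathsf R$ is small outside the KP-II regime, whatever the
arithmetic of $k_*$.
\begin{lemma}
\label{lem:local}
Let $\eps\to0$ along a sequence. Let $a'\in[a/2,a]$, $\theta\in\T^d$,
$\sigma\ge0$ and $z=a'+i\nu$ be such that $\eps^2|\mathsf R|\gtrsim1$. Then
$\sigma\lesssim\eps^3$, $|\theta|\lesssim\eps^2$ and $|z|\sim\eps$. Moreover the
parameters $(\Lambda,\theta_\perp)$ associated by \eqref{eq:scale} with
$\theta-i\sigma k_0$ are bounded.
\end{lemma}
\begin{proof}
We use the notation of \eqref{eq:sos} and pass to subsequences freely. Let
$\varrho=a'+\dist(\xi,2\pi\Z^d)$. Since
$|\mathsf R|\lesssim\varrho^2|\mathsf m^{-1}|$, there is a unit vector $y$ with
$|\mathsf my|\lesssim\eps^2\varrho^2$. By (H1),
\begin{equation}
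\label{eq:phonon}
\sum_b4\sin^2(\xi\cdot b/2)K_b\gtrsim\dist(\xi,2\pi\Z^d)^2 .
\end{equation}
If $|\lambda|\gg\varrho$, then $|\mathsf my|\sim|\lambda|^2$. If
$|\lambda|\ll\varrho$, then $\varrho\gg\eps$, and $|\mathsf my|\sim\varrho^2$ by
\eqref{eq:phonon}. Both are impossible, so $|\lambda|\sim\varrho$. Hence the left
hand side of \eqref{eq:sos} is $O(\eps^2\varrho/l)$.

Put $c_b=4\sinh^2(a'k_0\cdot b/2)/a'^2=(k_*\cdot b)^2+O(\eps^2)$. Then
$$1-\sum\frac{x_b^2}{l^2}\kappa_b=\Bigl(1-\frac{a'^2}{l^2}\Bigr)
+\frac{a'^2}{l^2}\Bigl(1-\sum c_b\kappa_b\Bigr)
+\frac{a'^2}{l^2}\sum c_b\sin^2\frac{\xi\cdot b}2\,\kappa_b ,$$
and all three terms are nonnegative. The first is at least $\sigma/l$. So
$\sigma\lesssim\eps^2\varrho$ and $l\sim\eps$. The second term then shows that
$y\to\be$ up to a phase. The remaining terms of \eqref{eq:sos} give
\begin{equation}
\label{eq:two}
\sum c_b\sin^2\frac{\xi\cdot b}2\,\kappa_b\lesssim\eps\varrho,\qquad
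\sum\Bigl(y_b-\frac{\nu x_b}l\Bigr)^2\kappa_b\lesssim\eps\varrho^3 .
\end{equation}

Let $\xi_0$ be a limit of $\xi$ modulo $2\pi\Z^d$, and let $K_b\be\ne0$. Then
$\sin(\xi_0\cdot b/2)=0$. This follows from the first inequality in
\eqref{eq:two} if $k_*\cdot b\ne0$, and from the second if $k_*\cdot b=0$. By
\eqref{eq:phonon}, $\xi_0=0$. Thus $\varrho\to0$ and $\nu\to0$, and we may take
$\xi$ and $\theta$ small.

Now $y_b-\nu x_b/l=-\theta\cdot b+O(\varrho^3)$, and
$\sum(\theta\cdot b)^2\kappa_b\gtrsim|\theta|^2$. So
$$|\theta|^2\lesssim\eps\varrho^3+\varrho^6.$$
In particular $\xi=\nu k_0+o(\varrho)$. The first inequality in \eqref{eq:two}
becomes $\nu^2\lesssim\eps\varrho+o(\varrho^2)$. As $\varrho\sim\eps+|\nu|$, we
get $\varrho\sim\eps$. Hence $\sigma\lesssim\eps^3$ and $|\theta|\lesssim\eps^2$.

The matrix $\mathsf m$ is unchanged if we replace $(z,\theta,\sigma)$ by
$(z+\sigma,\theta-i\sigma k_0,0)$. In the new variables, $\theta_\perp$ and
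$\eps\Lambda$ are bounded. The small eigenvalue in \eqref{eq:eig} is therefore
$2\eps^2\Lambda/\omega+O(\eps^2)$. It must be $O(\eps^2)$, so $\Lambda$ is
bounded.
\end{proof}

The symbol of $\mathsf R_{bb'}$ is
$(e^{-(zk_0-i\theta)\cdot b}-1)(e^{(zk_0-i\theta)\cdot b'}-1)\mathsf m^{-1}$. In
case (ii) of Lemma \ref{lem:symbol}, we thus have uniformly
$$\eps^2\mathsf R_{bb'}\to-(k_*\cdot b)(k_*\cdot b')\frac{\omega^2}{\mathsf P(\omega)}\,\be\otimes\be .$$
So $\mathcal I_\eps$ converges in norm on $e^{\mathfrak ax}L^2$, for
$1/16\le\mathfrak a\le1/4$, to a compact perturbation $\mathcal I_0$ of the
identity. The kernel of $\mathcal I_0$ consists of the vectors
$((k_*\cdot b)\be\,W')_b$ such that $W\in e^{\mathfrak ax}H^4$ and
\begin{equation}
\label{eq:KP}
\mathsf P(\pd_x)W=3\mu\bigl(\sech^2(x/2)W'\bigr)' .
\end{equation}
This is the linearized KP-II equation. Its explicit solutions are classical
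\cite{Bu,APS}, and we rederive what we need. Dividing $\Lambda$ and $\mathsf q$
by $\mu$, we may take $\mu=1$.
\begin{lemma}
\label{lem:KP}
Let $\re\Lambda\ge0$ and $\mathsf q\ge0$. Then \eqref{eq:KP} has a nonzero
solution in $e^{\mathfrak ax}H^4$ only if $\Lambda=\mathsf q=0$, and in that case
the solutions are the multiples of $\sech^2(x/2)$. For small complex
$(\Lambda,\mathsf q)$, a nonzero solution exists exactly on the zero set of an
analytic function $\mathsf E$. Counting $\mathsf q$ as a quantity of order two,
\begin{equation}
\label{eq:E}
\mathsf E=3\Lambda^2+\mathsf q+2\Lambda(\mathsf q-3\Lambda^2)+\text{terms of order at least four}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:reP}, $\mathsf P$ has no root with $0<\re\omega<1$. By continuity
from $\Lambda=\mathsf q=0$, it has exactly one root $\omega_+$ with
$\re\omega_+\ge1$. Again by \eqref{eq:reP}, $\re\omega_+>1$ unless
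$\Lambda=\mathsf q=0$. So the solutions of \eqref{eq:KP} that lie in the weighted
space near $x=-\infty$ form a line.

Direct substitution shows that, for any root $\omega$ of $\mathsf P$,
$$W=\pd_x\bigl\{e^{\omega x}\bigl(4\omega^3+2\omega-2\Lambda-6\omega^2\tanh(x/2)\bigr)\bigr\}$$
solves \eqref{eq:KP}. Moreover
$$W=\pm\omega\,\mathsf P(\omega\mp1)e^{\omega x}+O(e^{\re\omega\,x-|x|})
\quad\text{as $x\to\pm\infty$.}$$
For $\omega=\omega_+$ this solution spans the line, since
$\mathsf P(\omega_++1)\ne0$. It can lie in the weighted space near $+\infty$ only
if $\mathsf E:=\mathsf P(\omega_+-1)=0$. This is impossible when
$\re\omega_+>1$. If $\Lambda=\mathsf q=0$, then $W$ is a multiple of
$\sech^2(x/2)$.

For small complex parameters the root count is the same. The condition
$\mathsf E=0$ is then also sufficient, because $\re\omega_+-1<\mathfrak a$.
Finally, $\omega_+-1=\Lambda+\frac12(\mathsf q-3\Lambda^2)+\cdots$, which gives
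\eqref{eq:E}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
In view of Lemma \ref{lem:exist}, we have to prove (P3) and (P4).

We first work near $(\Lambda,\theta_\perp)=0$. The operator $\mathcal I_0(0)$ has
a one-dimensional kernel. Border $\mathcal I_\eps$ with fixed real vectors, as in
\eqref{eq:border}. This gives analytic reduced functions
$\Delta^\eps(\Lambda,\theta_\perp)$ which converge uniformly to $\Delta^0$ on a
fixed complex neighborhood of $0$. It also shows that the kernel of $L(0)$ has
dimension at most one, so it is spanned by $Q'$.

The inverses of $L$ and $\mathcal I_\eps$ are expressed through each other by
formulas with analytic coefficients. Each inverse is an analytic family divided
by its reduced function, and the reciprocal of that function is one of its matrix
elements. Hence $\Delta$ and $\Delta^\eps$ divide each other, and so they differ
by a nonvanishing analytic factor. In particular $\Delta^\eps$ has the form
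\eqref{eq:Dexp} as a function of $\theta$.

In the same way, $\Delta^0$ differs by a nonvanishing factor from the reduced
function of \eqref{eq:KP}. The latter has the same zeros as $\mathsf E$. Its
$\mathsf q$-derivative at $0$ is a nonzero multiple of $\int\sech^4(x/2)\,dx$.
Thus $\Delta^0$ is $\mathsf E$ times a nonvanishing factor.

For real $\theta$ we have $\Lambda=i\vartheta$ with $\vartheta\in\R$, and $k_0$
points along the positive $\vartheta$-axis. By \eqref{eq:E},
$$\mathsf E=(\mathsf q-3\vartheta^2)+2i\vartheta(\mathsf q+3\vartheta^2)+\cdots,$$
which is dissipative. All the factors above respect the symmetry
$\theta\mapsto-\bar\theta$. Such a factor multiplies $\Delta_2$ and $\Delta_3$ by
a nonzero real number, and adds to $\Delta_3$ a multiple of $\Delta_2$. So
$\Delta^0$ is dissipative up to sign. By Lemma \ref{lem:diss}, the same holds for
$\Delta^\eps$ and $\Delta$ when $\eps$ is small. This proves (P4).

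Lemma \ref{lem:diss} also gives a neighborhood of $0$, independent of $\eps$, in
which $\Delta^\eps\ne0$ for $\re\Lambda\ge0$, real $\theta_\perp$ and
$(\Lambda,\theta_\perp)\ne0$. All of this is uniform in
$\mathfrak a\in[1/16,1/4]$.

Suppose that (P3) fails along a sequence $\eps\to0$, at parameters
$(\theta,\sigma)\ne(0,0)$ and $a'\in[a/2,a]$. Then $\mathcal I_\eps$ is not
invertible, so $\sup_\nu\eps^2|\mathsf R|\gtrsim1$. By Lemma \ref{lem:local}, we
may assume that $(\Lambda,\theta_\perp)$ and $a'/\eps$ converge, with
$\re\Lambda\ge0$ and $\theta_\perp$ real. The operator $L(\theta,\sigma)$ on
$H^2_{a'}$ is conjugate to $L(\theta-i\sigma k_0)$ on $H^2_{a'+\sigma}$. Hence
$\mathcal I_0$ is not invertible at the limit. By Lemma \ref{lem:KP}, the limit
of $(\Lambda,\theta_\perp)$ is $0$. This contradicts the previous paragraph, and
(P3) follows.

It remains to treat the two crystals. We use Euclidean coordinates, in which
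$|b|=1$. Then $V_b(r)=v(|b+r|)$ with $v(x)=x^{-12}-2x^{-6}$. We have $v'(1)=0$
and $v'''(1)=-21v''(1)$. We normalize $v''(1)=1$, so that $K_b=b\otimes b$.

For (H1), take a large cluster about $0$ made of face-connected cells. These are
triangles in the first case, and tetrahedra and octahedra in the second. Each
cell is infinitesimally rigid, and so is the cluster. Let $E_0$ be the sum of
$(b\cdot D_bq)^2$ over the bonds of the cluster, each divided by the number of
bonds of its type. Then $E_0$ vanishes only on infinitesimal rigid motions, and
its sum over all translates is $\sum KDq\cdot Dq$.

Let $\mathsf G$ be the gradient of $q$ at $0$ formed with centered differences
along a basis of the lattice. By Plancherel's theorem, the sum of
$(\tr\mathsf G)^2-\tr\mathsf G^2$ over all translates is zero. This form is
positive on nonzero infinitesimal rotations. Adding a small multiple of it to
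$E_0$ gives (H1).

For (H2), let $|k|=1$. In the two cases,
$$\Gamma(k)=\tfrac38(I+2k\otimes k),\qquad
\Gamma(k)=\tfrac12\bigl(I+2k\otimes k-\operatorname{diag}(k_j^2)\bigr).$$
In both, $\Gamma(k)\le\frac12I+k\otimes k$ and $\Gamma(k)k\cdot k\ge1$. So the
largest eigenvalue $\Omega\ge1$ is simple, and its eigenvector can be chosen with
$\be\cdot k\ge1/\sqrt2$.

Put $x_b=(k\cdot b)(\be\cdot b)$. Then $x_b\ge-(1-\be\cdot k)/2>-1/6$. Also
$\sum x_b\le2$ and $\sum x_b^2=\Omega$, and there are at most six bonds. Summing
the inequality $(x_b+\frac16)(x_b-\frac12)^2\ge0$, we get
$$\sum x_b^3\ge\tfrac56\Omega-\tfrac5{12}\ge\tfrac5{12}\Omega .$$
Since $V_b'''(0)[\be,\be,\be]=-24(\be\cdot b)^3+3\,\be\cdot b$, we conclude that
$$\sum_b(k\cdot b)^3V_b'''(0)[\be,\be,\be]=-24\sum_bx_b^3+3\Omega\,\be\cdot k\le-7\Omega<0 .$$
Thus (H2) holds in every direction. The proof of Theorem \ref{thm:2} is complete.
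\end{proof}

\end{document}
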